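\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\p}{\partial}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\wh}{\widehat}

\title{Symplectic homology of Liouville domains in cotangent bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
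We compute the symplectic homology of every Liouville domain that is exactly embedded, with codimension zero, in the cotangent bundle of a closed manifold. Over a field it either vanishes, or the Viterbo transfer map identifies it with the homology of the free loop space of the base. The fundamental group of the base is arbitrary, and neither the domain nor its complement needs to be Weinstein. Consequences include a classification over the integers, the computation of Rabinowitz--Floer homology for the boundaries of such domains, an intersection theorem, and an obstruction to exact embeddings.
\end{abstract}

\maketitle

\section{Introduction}

Let us start with an experiment. Take the cotangent bundle of a closed manifold $Q$ and try to fit a Liouville domain into it. A ball fits, and so does a tube around the zero section. One can add handles to these, carve out Lagrangian discs, or thicken an exact Lagrangian. After each attempt, compute symplectic homology over a field. Only two answers ever seem to come up: zero, and the homology of the free loop space $\cL Q$. We prove that there is no third one.

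The natural language for this statement is that of Cieliebak and Oancea~\cite{CO}, who treat symplectic homology as a homology theory for pairs of Liouville cobordisms. Call a codimension zero embedding of a Liouville domain $(V,\lambda_V)$ into $T^*Q$ \emph{exact} if $\lambda_V$ differs from the pullback of $\lambda=p\,dq$ by an exact form. Together with a large disc bundle $W$, such an embedding defines a Liouville pair $(W,V)$, and hence an exact triangle
\begin{equation}\label{eq:triangle}
SH_*(W,V)\longrightarrow SH_*(W)\stackrel{i_!}{\longrightarrow} SH_*(V)\longrightarrow SH_{*-1}(W,V).
\end{equation}
Here $i_!$ is Viterbo's transfer map~\cite{V99}, a morphism of unital rings.

\smallskip
\noindent{\bf Convention} (coefficients). \emph{We use coefficients in a field $\K$, which is arbitrary if $Q$ is spin and has characteristic $2$ otherwise. Gradings and orientations on $V$ are induced from $T^*Q$.}
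\smallskip

With this convention $SH_*(W)\cong H_*(\cL Q)$, and the natural map $H^{n-*}(W)\to SH_*(W)$, $n=\dim Q$, is the inclusion of the constant loops~\cite{V96,Ab15}. Our main result says that the triangle~\eqref{eq:triangle} always degenerates.

\begin{theorem}\label{thm:main}
Let $Q$ be a closed connected manifold and let $V\hookrightarrow T^*Q$ be an exact embedding of a Liouville domain. Then exactly one of the following holds:

(i) $SH_*(V)=0$;

(ii) $SH_*(W,V)=0$, that is, the transfer map $H_*(\cL Q)\cong SH_*(W)\to SH_*(V)$ is an isomorphism.
\end{theorem}

Which alternative occurs may depend on the field. This dependence is the only freedom left over the integers.

\begin{theorem}\label{thm:Z}
If in addition $Q$ is spin, then either $SH_*(V;\Z)=0$, or there is a set of primes $P$ such that the transfer map induces an isomorphism
\[
H_*(\cL Q;\Z[P^{-1}])\stackrel{\cong}{\longrightarrow}SH_*(V;\Z).
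\]
\end{theorem}

To our knowledge the symplectic homology of Liouville subdomains of $T^*Q$ was previously determined in two general situations. The first is that of a neighbourhood of a closed exact Lagrangian $L$. There Theorem~\ref{thm:main} is a form of the statement that $L\to Q$ is a homotopy equivalence, which is the outcome of work of Fukaya--Seidel--Smith~\cite{FSS}, Nadler~\cite{N}, Abouzaid~\cite{Ab12} and Kragh~\cite{Kr}, and was reproved with sheaves by Guillermou~\cite{G}. The second is the closest to ours. Lazarev and Sylvan~\cite{LS} assume that $Q$ is simply connected and spin, and that both $V$ and $W\setminus\mathrm{int}\,V$ are Weinstein. They prove that the wrapped Fukaya category of $V$ either vanishes or is obtained from that of $T^*Q$ by inverting finitely many primes. They also show that every finite set of primes occurs if $\dim Q\ge5$.

Both lines of argument work with Lagrangians that come with $V$: the submanifold $L$ in the first case, and in the second the cocores of the complement, by which one takes a quotient~\cite{GPS}. A general Liouville domain provides neither. We remove all three hypotheses of~\cite{LS} at the level of symplectic homology. We do not compute the wrapped Fukaya category of $V$.

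\smallskip
\noindent{\bf Remark} (exactness). The hypothesis cannot be dropped. A neighbourhood of a small Lagrangian torus in a Darboux ball is a non-exactly embedded Liouville domain, and its symplectic homology is that of the loop space of the torus.
\smallskip

The following consequences are proved in~\S\ref{sec:applications}.

(a) The Rabinowitz--Floer homology of $\p V$ is either zero or isomorphic, as a ring, to that of the unit cotangent bundle. More generally, a Liouville cobordism between two nested subdomains has only three possible symplectic homologies.

(b) If $SH_*(V)\neq0$, then $H^*(Q)\to H^*(V)$ is injective. In particular, a contractible Liouville domain with $SH_*(V;\F_2)\ne0$ embeds exactly in no cotangent bundle of a closed manifold.

(c) Two exactly embedded Liouville domains with nonzero symplectic homology over the same field must intersect.

\smallskip
Here is how the proof goes. In~\cite{CO} the transfer map is a limit of continuation maps, in a finite action window, for Hamiltonians that vanish on the subdomain and tend to infinity elsewhere. We carry out this limit one level higher, for the sheaf quantizations of the Hamiltonian flows, of which Floer homology is the trace. The limit is an idempotent functor, of a kind introduced by Tamarkin~\cite{T} and studied by Chiu~\cite{C} and Kuo~\cite{Ku}. What distinguishes a Liouville domain from a general cobordism in~\cite{CO} is that it has no generators of negative action. We prove a version of this fact for the functor (Lemma~\ref{lem:bound}). It allows us to forget the action filtration, much as Guillermou does for the quantization of a Lagrangian~\cite{G}, and we are left with an idempotent functor on local systems over $Q$. This functor commutes with tensor products, so it is determined by a single complex of vector spaces with an idempotent unit. Over a field there are just two of those. The idea of using an action of the base to constrain a localization is due to Lazarev and Sylvan, who use the cochains of $Q$. The passage from sheaves back to Floer homology is the comparison theorem of~\cite{GV,KSZ}.

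Two directions remain open to us. One is to formulate Theorem~\ref{thm:main} with the DG local coefficients of~\cite{BDHO}, which should give information on the homotopy type of $V$. The other is to decide whether the set $P$ in Theorem~\ref{thm:Z} can be infinite.

\section{Symplectic homology of a Liouville subdomain}

\subsection{The Hamiltonians}\label{sec:Ham}
We fix a Riemannian metric on $Q$ and identify $V$, which may be disconnected, with its image in $T^*Q$. By exactness there is a compactly supported function $f$ such that $\lambda'=\lambda+df$ restricts to $\lambda_V$. Let $W$ be a disc bundle whose interior contains $V$ and the support of $f$. Then $(W,V)$ is a Liouville pair for $\lambda'$, and the completion of $W$ is $T^*Q$. Our sign conventions are those of~\cite{CO}:
\[
d\lambda(X_H,\cdot)=-dH,\qquad A_H(x)=\int x^*\lambda-\int H(x(t))\,dt .
\]
On closed loops the forms $\lambda$ and $\lambda'$ define the same action.

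Throughout the paper $U$ stands for either $V$ or $W$. The Liouville flow of $\lambda'$ gives an outer collar $[1,1+3\varepsilon]\times\p U$ on which $\lambda'=r\alpha$, with $\alpha=\lambda'|_{\p U}$. We take $\varepsilon$ so small that the collar of $V$ lies in the interior of $W$. Let $h:\R\to[0,1]$ be a smooth nondecreasing function which vanishes exactly on $(-\infty,1]$, is convex on $[1,1+\varepsilon]$, and equals $1$ on $[1+2\varepsilon,\infty)$. Define $H_U$ to be $0$ on $U$, to be $h(r)$ on the collar, and to be $1$ elsewhere. Thus
\begin{equation}\label{eq:H}
0\le H_W\le H_V\le1,\qquad H_U^{-1}(0)=U.
\end{equation}
The open neighbourhood $N_U=U\cup\big([1,1+\varepsilon)\times\p U\big)$ of $U$ is invariant under the flow of $H_U$. We set
\[
C=2\max|f|.
\]

\begin{lemma}[action of chords]\label{lem:chords}
Every trajectory $x:[0,s]\to N_U$ of $X_{H_U}$, closed or not, satisfies $A_{H_U}(x)\ge-C$.
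\end{lemma}

\begin{proof}
The function $\lambda'(X_{H_U})-H_U$ vanishes on $U$ and equals $rh'(r)-h(r)$ on the collar. The latter vanishes at $r=1$ and has derivative $rh''(r)\ge0$ on $[1,1+\varepsilon]$. So the action computed with $\lambda'$ is nonnegative. Replacing $\lambda'$ by $\lambda$ changes it by $f(x(0))-f(x(s))$.
\end{proof}

\subsection{The transfer map as a limit}\label{sec:limit}
Let $G$ be a Hamiltonian equal to a constant $M$ outside a compact set, and let $-M<a<b$ be regular values of $A_G$. The filtered Floer homology $FH_*^{(a,b)}(G)$ is defined by a small perturbation with small slope at infinity, and it is finite dimensional. Continuation maps go from smaller to larger Hamiltonians. We use the standard fact that a monotone homotopy induces an isomorphism on $FH_*^{(a,b)}$ if $a$ and $b$ remain regular values along it.

Choose increasing sequences $s_i\to\infty$, $b_i\to\infty$ of positive numbers and a number $a<-C$, in such a way that $a$ and all the $b_j$ are regular values of the action for all the Hamiltonians $s_iH_U$. This holds for generic $a$ and $b_j$. After discarding finitely many terms we have $s_1>1-a$.

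\begin{lemma}\label{lem:limit}
There are isomorphisms
\[
SH_*(U)\cong\varinjlim_i FH_*^{(a,b_i)}(s_iH_U),\qquad U=V,W,
\]
under which $i_!$ is the limit of the continuation maps from $s_iH_W$ to $s_iH_V$.
\end{lemma}

\begin{proof}
We recall the description in~\cite[\S2.4, \S5.1]{CO}. The group $SH_*(U)$ is the direct limit of $FH_*^{(a,b)}(G)$ over $b\to\infty$ and over the Hamiltonians $G$ on $T^*Q$ which vanish on $U$ and are linear in $|p|$ at infinity, with a slope $\mu>0$ that is not the length of a closed geodesic. The transfer map is the limit of the continuation maps. No limit over $a<0$ is needed because $U$ is a Liouville domain.

Given such a $G$, let $G^\flat\le G$ be obtained by bending $G$ concavely near $|p|=R$ so that it becomes constant. The new $1$-periodic orbits have action at most $-R\delta+O(1)$, where $\delta>0$ is the distance from $\mu$ to the union of $0$ and the length spectrum. For large $R$ they lie below $a$, and they stay there as $R\to\infty$. Hence $FH_*^{(a,b)}(G^\flat)\to FH_*^{(a,b)}(G)$ is an isomorphism. The direct limit can therefore be taken over the Hamiltonians that vanish on $U$ and are constant at infinity.

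The Hamiltonians $s_iH_U$ are of this kind. By~\eqref{eq:H}, any Hamiltonian of this kind is dominated by $s_iH_U$ plus an arbitrarily small constant, for $i$ large enough. Such a constant does not affect the groups in a window with regular endpoints. All the identifications are continuation maps, so they are compatible with $i_!$.
\end{proof}

\section{Wrapping sheaves}

\subsection{Quantization}\label{sec:quantization}
We work in the unbounded derived $\infty$-category of sheaves of $\K$-vector spaces, call its objects sheaves, and write $SS$ for the microsupport~\cite{KS}. A \emph{local system} is a locally constant sheaf in this sense, with no finiteness condition. For a locally closed set $Z$ we write $\cF_Z=\cF\otimes\K_Z$. Covectors on $Q\times\R_t$ are written $(q,p,t,\tau)$, and $\sigma$ is dual to an additional real parameter $s$.

A \emph{kernel} is a sheaf on $Q\times Q\times\R_t$. Kernels act on sheaves over $Q\times\R_t$, and on each other, by the convolution $\circ$: one takes the tensor product, followed by the proper direct image which forgets the middle copy of $Q$ and adds the $t$-coordinates. Let $\Delta\subset Q\times Q$ be the diagonal and put
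\[
\cK_0=\K_{\Delta\times[0,\infty)}.
\]
The Tamarkin category $\cT$ consists of the sheaves $\cF$ on $Q\times\R$ for which the natural map $\cK_0\circ\cF\to\cF$ is an isomorphism~\cite{T,GS}. It is closed under colimits and contains all sheaves $\cG\boxtimes\K_{[c,\infty)}$. Its objects satisfy $SS(\cF)\subset\{\tau\ge0\}$, and their compactly supported cohomology on each open ray $\{q\}\times(-\infty,t_0)$ vanishes. We single out
\[
\one=\K_{Q\times[0,\infty)},\qquad \cF_y=\K_{\{y\}\times[0,\infty)},\quad y\in Q.
\]

Let $H:T^*Q\to\R$ be equal to a constant $M$ outside a compact set. The function $\wh H(q,p,t,\tau)=\tau H(q,p/\tau)$ extends smoothly to the complement of the zero section. Its Hamiltonian flow $\wh\phi^s$ preserves $\tau$ and $\wh H$. For $\tau>0$ the point $z=(q,p/\tau)$ follows the flow of $H$, while
\begin{equation}\label{eq:t}
\dot t=H(z)-\lambda(X_H(z)).
\end{equation}
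Thus $t$ changes by minus the action of the trajectory. Where $|p|$ is large compared to $|\tau|$, the flow is the translation in $t$ with speed $M$.

We use the theorem of Guillermou, Kashiwara and Schapira in the following form, see~\cite[\S3]{GKS}, \cite[\S6]{GS} and, for unbounded complexes,~\cite{Ku}.

\begin{theorem}[quantization]\label{thm:GKS}
There is a sheaf $\cK=\cK^H$ on $Q\times Q\times\R_t\times\R_s$, with restrictions $\cK_s$ and with $\cK_0$ as above, which has the following properties.

(i) For $\cF\in\cT$, the sheaf $\cK\circ\cF$ on $Q\times\R_t\times\R_s$ is the unique one that restricts to $\cF$ at $s=0$ and has microsupport in $\{\sigma=-\wh H\}$.

(ii) Outside the zero sections we have $SS(\cK_s\circ\cF)=\wh\phi^s(SS(\cF))$, and $SS(\cK\circ\cF)$ consists of the points $(\wh\phi^s(\xi),s,-\wh H(\xi))$ with $\xi\in SS(\cF)$ and $s\in\R$.

(iii) The sheaf $\cK\circ\cK$ is the pullback of $\cK$ under $(s,s')\mapsto s+s'$.
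\end{theorem}

Suppose that $H\ge0$, and let $\pi$ be the projection which forgets $s$. Then $SS(\cK)\subset\{\sigma\le0\}$, so that $\pi_!(\cK_{\{s\le s_0\}})=0$ and
\begin{equation}\label{eq:slice}
\cK_{s_0}\cong\pi_!(\cK_{\{s<s_0\}})[1].
\end{equation}
Inclusions of open rays then give \emph{continuation maps} $\cK_s\to\cK_{s'}$ for $s\le s'$. The same construction, applied to the linear homotopy, gives continuation maps $\cK^G_1\to\cK^{G'}_1$ whenever $G\le G'$. They are compatible with composition, and they agree with the previous ones for $G=sH$, $G'=s'H$, see~\cite[\S3]{Ku}.

\subsection{The wrapping functor}
For $\cK=\cK^{H_U}$ we define
\[
\cP_U=\pi_!\cK[1]=\varinjlim_i\cK_{s_i},\qquad L_U=\cP_U\circ(-):\cT\to\cT.
\]
The continuation map $\cK_0\to\cP_U$ defines a natural transformation $\eta=\eta^U:\id\to L_U$. We call $\cF$ \emph{$U$-local} if $\eta_\cF$ is an isomorphism. The next proposition is a variant of the results of~\cite{T,C,Ku}, and we include its short proof.

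\begin{proposition}\label{prop:local}
The functor $L_U$ is left adjoint to the inclusion of the $U$-local objects, with unit $\eta$. An object $\cF\in\cT$ is $U$-local if and only if $\wh H_U$ vanishes on $SS(\cF)$.
\end{proposition}

\begin{proof}
If $\cK\circ\cF$ is constant in $s$, then $\eta_\cF$ is an isomorphism by~\eqref{eq:slice}. Theorem~\ref{thm:GKS}(iii) and the change of variables $(s,s')\mapsto(s,s+s')$ show that $\cK\circ\cP_U$ and $\cP_U\circ\cK$ are constant in $s$. Hence both $\eta L_U$ and $L_U\eta$ are isomorphisms. This implies the first assertion~\cite[Proposition~5.2.7.4]{L}. It also shows that $\cF$ is $U$-local if and only if $\cK\circ\cF$ is constant in $s$. The latter means that $\sigma$ vanishes on $SS(\cK\circ\cF)$ \cite[Proposition~5.4.5]{KS}, and we conclude by Theorem~\ref{thm:GKS}(ii).
\end{proof}

Local systems on $Q$ act on $\cT$ by pullback and tensor product.

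\begin{lemma}[linearity]\label{lem:linear}
For a local system $\cE$ on $Q$ and $\cF\in\cT$ there is an isomorphism $L_U(\cE\otimes\cF)\cong\cE\otimes L_U\cF$ which carries $\eta_{\cE\otimes\cF}$ to $\id\otimes\eta_\cF$.
\end{lemma}

\begin{proof}
Locally $\cE$ is a direct sum of shifts of the constant sheaf, so tensoring with it does not enlarge the microsupport. Thus $\cE\otimes(\cK\circ\cF)$ has microsupport in $\{\sigma=-\wh H_U\}$, and it restricts to $\cE\otimes\cF$ at $s=0$. By Theorem~\ref{thm:GKS}(i) it is isomorphic to $\cK\circ(\cE\otimes\cF)$. Both $L_U\cF$ and $\eta_\cF$ are obtained from $\cK\circ\cF$ by cutting off in $s$ and applying $\pi_!$. These operations commute with $\cE\otimes(-)$ by the projection formula.
\end{proof}

The continuation maps from $s_iH_W$ to $s_iH_V$ induce in the limit a map
\[
\rho:\cP_W\longrightarrow\cP_V,\qquad \rho\circ\eta^W=\eta^V .
\]

\begin{lemma}\label{lem:rho}
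For $\cF\in\cT$, the map $\rho:L_W\cF\to L_V\cF$ is isomorphic to the unit $\eta^V:L_W\cF\to L_VL_W\cF$.
\end{lemma}

\begin{proof}
By~\eqref{eq:H} and Proposition~\ref{prop:local}, every $V$-local object is $W$-local. Hence $L_V$ turns $\eta^W_\cF$ into an isomorphism. It does the same to $\eta^V_\cF$, and therefore to $\rho$. The target of $\rho$ is $V$-local, so the claim follows from the naturality of $\eta^V$.
\end{proof}

\subsection{A lower bound on the action}
The following lemma is the only place in the sheaf argument where we use that $V$ is an exactly embedded Liouville domain.

\begin{lemma}[no negative action]\label{lem:bound}
Let $\cG$ be any sheaf on $Q$ and $\cF=\cG\boxtimes\K_{[0,\infty)}$. Then $L_U\cF$ is locally constant on $Q\times(C,\infty)$.
\end{lemma}

\begin{proof}
Let $\xi=(q,p,t,\tau)$ be a nonzero covector in $SS(L_U\cF)$. We must show that $t\le C$. The microsupport of a colimit lies in the closure of the union of the microsupports of the terms, see~\cite[Exercise~V.7]{KS} and~\cite{GV}. Applying this to all tails of the sequence, we find nonzero covectors
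\[
\xi_k=(q_k,p_k,t_k,\tau_k)\in SS(\cK_{s'_k}\circ\cF),\qquad \xi_k\to\xi,\quad s'_k\to\infty .
\]
By Theorem~\ref{thm:GKS}(ii), $\xi_k$ is the image under $\wh\phi^{s'_k}$ of a covector in $SS(\cF)$. The $t$-coordinate of that covector is nonnegative, and it is zero if $\tau_k>0$.

Suppose that $\tau=0$. Then $p\neq0$, so for large $k$ the covector $\xi_k$ lies in the region where the flow is the translation in $t$ with speed $1$. This gives $t_k\ge s'_k\to\infty$, which is absurd.

Hence $\tau>0$. Since $L_U\cF$ is $U$-local, Proposition~\ref{prop:local} shows that $(q,p/\tau)\in U$. For large $k$ we therefore have $\tau_k>0$ and $(q_k,p_k/\tau_k)\in N_U$. By~\eqref{eq:t}, $-t_k$ is the action of a trajectory of $X_{H_U}$ in $N_U$. Lemma~\ref{lem:chords} gives $t_k\le C$, and so $t\le C$.
\end{proof}

The restriction of $\cP_U$ to $Q\times\{y\}\times\R$ is $L_U\cF_y$. By the lemma, $\cP_U$ is constant on each ray $\{(q,y)\}\times(C,\infty)$. Its restriction to $\{t>C\}$ is thus the pullback of a sheaf on $Q\times Q$ \cite[\S2.7]{KS}, which we denote by $\cP_U^\infty$. We write $\rho^\infty:\cP_W^\infty\to\cP_V^\infty$ for the map induced by $\rho$.

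\section{The dichotomy for kernels}

In this section we prove the sheaf counterpart of Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:dichotomy}
Either $\cP_V^\infty=0$, or $\rho^\infty$ is an isomorphism.
\end{proposition}

We call $\cF\in\cT$ \emph{tame} if it is locally constant on $Q\times(c,\infty)$ for some $c$. Its restriction to $Q\times\{t\}$, $t>c$, is then a local system which does not depend on $t$. We denote it by $\cF^\infty$. By Lemma~\ref{lem:bound} the object $L_V\one$ is tame, and $\eta^V_\one$ induces a map of local systems
\[
u:\K_Q=\one^\infty\longrightarrow\cB:=(L_V\one)^\infty .
\]
This one map determines the effect of $L_V$ on all tame objects.

\begin{lemma}\label{lem:tame}
If $\cF$ is tame, then so is $L_V\cF$, and the map $\cF^\infty\to(L_V\cF)^\infty$ induced by $\eta^V_\cF$ is isomorphic to
\[
\id\otimes u:\cF^\infty\longrightarrow\cF^\infty\otimes\cB .
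\]
\end{lemma}

\begin{proof}
We first claim that if $\cF'\in\cT$ is supported in $\{t\le c\}$, then $L_V\cF'$ is supported in $\{t\le c+C'\}$ for any $C'>C$. Consider the exact triangle
\[
(\cP_V)_{\{t<C'\}}\longrightarrow\cP_V\longrightarrow\cP_V^\infty\boxtimes\K_{[C',\infty)} .
\]
Convolution adds the $t$-coordinates, so the first term sends $\cF'$ to a sheaf supported in $\{t\le c+C'\}$. The third term equals $(\cP_V^\infty\boxtimes\K_{\{C'\}})\circ\cK_0$. Since $\cK_0\circ\cF'\cong\cF'$, it also sends $\cF'$ to a sheaf supported in $\{t\le c+C'\}$. This proves the claim.

Now let $\cF$ be tame. For large $c$ we have an exact triangle
\[
\cF_{\{t<c\}}\longrightarrow\cF\stackrel{j}{\longrightarrow}\cF^\infty\boxtimes\K_{[c,\infty)} .
\]
The last two terms lie in $\cT$, hence so does the first. By the claim, both $j$ and $L_Vj$ are isomorphisms over $Q\times(c+C',\infty)$. By naturality of $\eta^V$ we may therefore replace $\cF$ by $\cF^\infty\boxtimes\K_{[c,\infty)}$. This is a translate in $t$ of $\cF^\infty\otimes\one$. The functor $L_V$ and its unit commute with translations, so Lemma~\ref{lem:linear} finishes the proof.
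\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dichotomy}]
Apply Lemma~\ref{lem:tame} to the tame object $L_V\one$. This object is $V$-local, so the map
\[
\id\otimes u:\cB\longrightarrow\cB\otimes\cB
\]
is an isomorphism. In other words $\cB\otimes\mathrm{cone}(u)=0$. Over a field, the tensor product of two complexes with nonzero cohomology has nonzero cohomology. Both factors are local systems on the connected manifold $Q$, so one of them vanishes. Thus either $\cB=0$ or $u$ is an isomorphism.

Next apply Lemma~\ref{lem:tame} to $L_W\cF_y$, which is tame by Lemma~\ref{lem:bound}. In view of Lemma~\ref{lem:rho}, the restriction of $\rho^\infty$ to $Q\times\{y\}$ is isomorphic to
\[
\id\otimes u:(L_W\cF_y)^\infty\longrightarrow(L_W\cF_y)^\infty\otimes\cB .
\]
This holds for every $y\in Q$. So $\cP_V^\infty=0$ if $\cB=0$, and $\rho^\infty$ is an isomorphism if $u$ is.
\end{proof}

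\section{The transfer map}

\subsection{Floer homology as a trace}
For a kernel $\cP$ and real numbers $a<b$ we put
\[
T^{(a,b)}(\cP)=H_c^*\big(\Delta\times(-b,-a];\cP\big).
\]
Extension by zero defines maps $T^{(a,b)}\to T^{(a,b')}$ for $b\le b'$. We rely on the following comparison theorem of Kuo, Shende and Zhang~\cite{KSZ}. It rests on the work of Guillermou and Viterbo~\cite[Appendix~E]{GV}, and its version for generating functions goes back to~\cite{V96}.

\begin{theorem}[comparison]\label{thm:comparison}
Let $G:T^*Q\to\R$ be equal to $M$ outside a compact set, and let $-M<a<b$ be regular values of $A_G$. There is an isomorphism
\[
FH_*^{(a,b)}(G)\cong T^{(a,b)}(\cK_1^G),
\]
which reverses degrees up to a fixed shift. It commutes with the maps that increase $b$, and with the continuation maps between Hamiltonians $G\le G'$ having the same constant $M$.
\end{theorem}

The usual formulation has $M=0$ and uses cohomology. Adding a constant translates both sides, and one passes to homology by dualizing finite dimensional spaces.

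We compare two morphisms of direct sequences, with the data $a,b_i,s_i$ of~\S\ref{sec:limit}:
\begin{align}
FH_*^{(a,b_i)}(s_iH_W)&\longrightarrow FH_*^{(a,b_i)}(s_iH_V),\label{eq:Floer}\\
T^{(a,b_i)}(\cK^{H_W}_{s_i})&\longrightarrow T^{(a,b_i)}(\cK^{H_V}_{s_i}).\label{eq:sheaf}
\end{align}
The constants at infinity depend on $i$, so Theorem~\ref{thm:comparison} does not apply to them directly. The following weaker statement will be enough.

\begin{lemma}\label{lem:squares}
For each $i<j$, the commutative square formed by stages $i$ and $j$ of~\eqref{eq:Floer} is isomorphic to the one formed by stages $i$ and $j$ of~\eqref{eq:sheaf}.
\end{lemma}

\begin{proof}
Let $\chi=\chi(|p|)$ be a nondecreasing function which vanishes on a large disc bundle, equals $s_j-s_i$ outside a compact set, and satisfies $|p|\,\chi'(|p|)\le1$. It exists because $\int^\infty dr/r$ diverges. We take the disc bundle so large that $H_V=H_W=1$ on the support of $\chi$, and that $\chi'$ is smaller than the length of every closed geodesic. Then
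\[
s_iH_U\le s_iH_U+\chi\le s_jH_U .
\]
The four Hamiltonians $s_iH_U+\chi$ and $s_jH_U$, $U=V,W$, have the same constant $s_j$ at infinity, so Theorem~\ref{thm:comparison} identifies the two squares that they define. It remains to see that, in both theories, the continuation map from $s_iH_U$ to $s_iH_U+\chi$ is an isomorphism in the window $(a,b_i)$.

For Floer homology, consider the homotopy $s_iH_U+\theta\chi$, $\theta\in[0,1]$. Its $1$-periodic orbits in the support of $\chi$ are constant and have action at most $-s_i<a$. The other orbits and their actions do not depend on $\theta$. So the continuation map is an isomorphism.

For sheaves, the flows of $\chi$ and $H_U$ commute, so the homotopy is quantized by $\cK^\chi_\theta\circ\cK^{H_U}_{s_i}$. Fix $y\in Q$. A covector in $SS(\cK^{H_U}_{s_i}\circ\cF_y)$ at which $\wh\chi\ne0$ lies in the region where $H_U=1$, and hence has $t\ge s_i$. By~\eqref{eq:t}, the flow of $\wh\chi$ changes $t$ with speed at least $-1$. Theorem~\ref{thm:GKS}(ii) now shows that the family $\cK^\chi_\theta\circ\cK^{H_U}_{s_i}\circ\cF_y$, $\theta\in[0,1]$, is constant in $\theta$ over $\{t<s_i-1\}$. As $y$ is arbitrary, the continuation map of kernels is an isomorphism over this set. The set contains the window, because $-a<s_i-1$.
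\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
We first compute the limit of~\eqref{eq:sheaf}. Compactly supported cohomology commutes with colimits of sheaves and with increasing unions of open subsets. Hence
\[
\varinjlim_i T^{(a,b_i)}(\cK^{H_U}_{s_i})=H_c^*\big(\Delta\times(-\infty,-a];\cP_U\big).
\]
The open part $\Delta\times(-\infty,-a)$ contributes nothing, since the sheaves $L_U\cF_y$ belong to $\cT$. We chose $-a>C$, so the limit equals $H^*(\Delta;\cP_U^\infty)$, and the limit of the maps~\eqref{eq:sheaf} is induced by $\rho^\infty$. By Proposition~\ref{prop:dichotomy}, either its target vanishes or it is an isomorphism.

Now let $g_i:A_i\to B_i$ be any morphism of direct sequences of finite dimensional vector spaces. We have $\varinjlim B_i=0$ if and only if for every $i$ there is $j>i$ such that $B_i\to B_j$ is zero. The map $\varinjlim g_i$ is an isomorphism if and only if for every $i$ there is $j>i$ such that
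\[
\ker g_i\subset\ker(A_i\to A_j)\qquad\text{and}\qquad \mathrm{im}(B_i\to B_j)\subset\mathrm{im}\,g_j .
\]
Both criteria depend only on the isomorphism classes of the squares formed by two stages. By Lemma~\ref{lem:squares}, the alternative that we proved for~\eqref{eq:sheaf} therefore holds for~\eqref{eq:Floer} as well. By Lemma~\ref{lem:limit}, either $SH_*(V)=0$ or $i_!$ is an isomorphism. The second case is equivalent to $SH_*(W,V)=0$ by~\eqref{eq:triangle}. The two cases exclude each other because $H_*(\cL Q)\neq0$.\hfill$\square$

\section{Applications}\label{sec:applications}

\subsection{Integer coefficients}
For a Liouville domain, symplectic homology is a direct limit of homologies of complexes of free abelian groups, and the transfer map is induced by a chain map between the mapping telescopes. The universal coefficient theorem therefore applies to both.

\begin{proof}[Proof of Theorem~\ref{thm:Z}]
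Let $P$ be the set of primes $\ell$ with $SH_*(V;\F_\ell)=0$. These primes act invertibly on $SH_*(V;\Z)$.

Suppose that $SH_*(V;\Q)\neq0$, and consider the cone of the chain level transfer map tensored with $\Z[P^{-1}]$. By Theorem~\ref{thm:main} it is acyclic with coefficients in $\Q$, and with coefficients in $\F_\ell$ for $\ell\notin P$. It is trivially acyclic with coefficients in $\F_\ell$ for $\ell\in P$. Hence it is acyclic, which gives the required isomorphism.

Suppose that $SH_*(V;\Q)=0$. The unit of the ring $SH_*(V;\Z)$ is then torsion, so some integer $N\ge1$ annihilates $SH_*(V;\Z)$. It follows that $N^2$ annihilates $SH_*(V;\Z/\ell^k)$ for all $\ell$ and $k$. If there were a prime $\ell\notin P$, the transfer map would be an isomorphism modulo $\ell$, and hence modulo $\ell^k$ for all $k$. This is impossible for large $k$, because $H_0(\cL Q;\Z/\ell^k)$ has elements of order $\ell^k$. So all primes belong to $P$, and $SH_*(V;\Z)=0$.
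\end{proof}

\subsection{Cobordisms and Rabinowitz--Floer homology}
We use the symplectic homology of filled Liouville cobordisms from~\cite{CO}. For the trivial cobordism over $\p V$, filled by $V$, this group is denoted $SH_*(\p V)$ and equals Rabinowitz--Floer homology~\cite[\S8.1]{CO}. The unit cotangent bundle $S^*Q$ is understood to be filled by the disc bundle.

\begin{corollary}\label{cor:RFH}
Let $V\subset T^*Q$ be an exactly embedded Liouville domain. If $SH_*(V)=0$, then $SH_*(\p V)=0$. Otherwise there is a ring isomorphism $SH_*(\p V)\cong SH_*(S^*Q)$.
\end{corollary}

\begin{proof}
The first assertion holds for every Liouville domain~\cite[\S9.3]{CO}. Let $SH_*(V)\ne0$, and let $X=W\setminus\mathrm{int}\,V$. Theorem~\ref{thm:main} and excision~\cite[\S6]{CO} give $SH_*(X,\p^-X)=0$. This group has no generators of negative action, so algebraic duality~\cite[\S3.3]{CO} gives $SH^*(X,\p^-X)=0$. Poincar\'e duality~\cite[\S3.2]{CO} then gives $SH_*(X,\p^+X)=0$. By the exact triangles of the pairs $(X,\p^\pm X)$, both transfer maps
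\[
SH_*(\p V)\longleftarrow SH_*(X)\longrightarrow SH_*(\p W)
\]
are isomorphisms. They preserve products by~\cite[\S10]{CO}.
\end{proof}

\begin{corollary}
Let $V_+\subset T^*Q$ be an exactly embedded Liouville domain, let $V_-\subset\mathrm{int}\,V_+$ be a Liouville subdomain, and let $X=V_+\setminus\mathrm{int}\,V_-$ be filled by $V_-$. Then
\[
SH_*(X)\cong\begin{cases}
0&\text{if }SH_*(V_+)=0,\\
H_*(\cL Q)&\text{if }SH_*(V_+)\neq0\text{ and }SH_*(V_-)=0,\\
SH_*(S^*Q)&\text{if }SH_*(V_-)\neq0.
\end{cases}
\]
\end{corollary}

\begin{proof}
If $SH_*(V_+)=0$, then $SH_*(V_-)=0$ because the transfer map is unital. Whenever $SH_*(V_-)=0$, excision and~\cite[\S9.3]{CO} give $SH_*(V_+,X)\cong SH_*(V_-,\p V_-)=0$, so that $SH_*(X)\cong SH_*(V_+)$. The first two cases now follow from Theorem~\ref{thm:main}. In the third case the transfer maps from $W$ to both $V_+$ and $V_-$ are isomorphisms, hence so is the one from $V_+$ to $V_-$. The proof of Corollary~\ref{cor:RFH} gives $SH_*(X)\cong SH_*(\p V_+)\cong SH_*(S^*Q)$.
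\end{proof}

\subsection{Embeddings and intersections}

\begin{corollary}\label{cor:injective}
If $V\subset T^*Q$ is an exactly embedded Liouville domain with $SH_*(V)\ne0$, then the projection induces an injection $H^*(Q;\K)\to H^*(V;\K)$.
\end{corollary}

\begin{proof}
The transfer map is compatible with restriction in singular cohomology~\cite[\S7.5]{CO}. So the composition $H^{n-*}(W)\to SH_*(W)\to SH_*(V)$ factors through $H^{n-*}(V)$. Its first arrow is injective, because evaluation at the base point is a left inverse to the inclusion of the constant loops. Its second arrow is an isomorphism by Theorem~\ref{thm:main}.
\end{proof}

For example, a Liouville domain $V^{2n}$ with $H^n(V;\F_2)=0$ and $SH_*(V;\F_2)\neq0$ has no exact embedding into the cotangent bundle of any closed $n$-manifold. This applies to the exotic Stein structures on Euclidean space constructed by McLean~\cite{M}.

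\begin{corollary}\label{cor:intersect}
Let $V_1,V_2\subset T^*Q$ be exactly embedded Liouville domains with $SH_*(V_1)\ne0$ and $SH_*(V_2)\ne0$. Then $V_1\cap V_2\neq\varnothing$. In particular, if $SH_*(V_1;\F_2)\neq0$, then $V_1$ meets every closed exact Lagrangian in $T^*Q$.
\end{corollary}

\begin{proof}
If the two domains were disjoint, their union would be an exactly embedded Liouville domain. By functoriality, the transfer map to $V_1$ factors as
\[
SH_*(W)\longrightarrow SH_*(V_1)\oplus SH_*(V_2)\longrightarrow SH_*(V_1),
\]
where the second arrow is the projection. By Theorem~\ref{thm:main} the first arrow and the composition are both isomorphisms, which forces $SH_*(V_2)=0$. For the last assertion, take for $V_2$ an arbitrarily thin Weinstein neighbourhood of the Lagrangian $L$. It is exactly embedded, and $SH_*(V_2;\F_2)\cong H_*(\cL L;\F_2)\neq0$ as ungraded vector spaces.
\end{proof}

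\end{document}
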